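\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\crank}{crank}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{A bijective proof of Dyson's rank conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank of a partition is its largest part minus its number of parts. In 1944 Dyson conjectured that the rank modulo $5$ splits the partitions of $5n+4$ into five equal classes, and that the rank modulo $7$ splits the partitions of $7n+5$ into seven. The known proofs are analytic. We give a bijective proof, by constructing a permutation $\Gamma$ of these partitions with
\[
\Gamma^t=1,\qquad \rank(\Gamma\lambda)\equiv\rank(\lambda)+1\pmod t,\qquad t=5,7.
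\]
The construction combines Dyson's adjoint, a lattice of $t$-cores and the involution principle. On a partition of $n$ it takes $O(\sqrt n\log n)$ moves on average. The same method gives bijections for all the other rank identities on Dyson's list, and for the classes of the Andrews--Garvan crank modulo $5$, $7$ and $11$. We also construct $5$-cycles for all the BG-rank congruences of Berkovich and Garvan.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

By a partition $\lambda=(\lambda_1,\lambda_2,\ldots)$ we mean a finite, weakly decreasing list of positive integers, padded with zeros when convenient. We write $|\lambda|$ for the sum of its parts, $\ell(\lambda)$ for their number and $\lambda'$ for the conjugate partition. The set of partitions of $n$ is $\PP(n)$, and $p(n)$ is its cardinality. Ramanujan's congruences state that, for $t=5,7,11$,
\begin{equation}\label{eq:ram}
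p(n)\equiv0\pmod t\qquad\text{if }24n\equiv1\pmod t.
\end{equation}

To explain the first two, Dyson \cite{D44} introduced the statistic
\[
\rank(\lambda)=\lambda_1-\ell(\lambda).
\]
Let $N(b,t,n)$ count the partitions of $n$ with rank congruent to $b$ modulo $t$. Dyson conjectured that for every $b$
\begin{equation}\label{eq:dyson}
N(b,5,5n+4)=\frac{p(5n+4)}5,\qquad N(b,7,7n+5)=\frac{p(7n+5)}7.
\end{equation}
The other identities on his list are
\begin{equation}\label{eq:list}
\begin{aligned}
N(1,5,5n+1)&=N(2,5,5n+1),\\
N(0,5,5n+2)&=N(2,5,5n+2),\\
N(2,7,7n)&=N(3,7,7n),\\
N(1,7,7n+1)&=N(2,7,7n+1)=N(3,7,7n+1),\\
N(0,7,7n+2)&=N(3,7,7n+2),\\
N(0,7,7n+3)&=N(2,7,7n+3),\\
N(1,7,7n+3)&=N(3,7,7n+3),\\
N(0,7,7n+4)&=N(1,7,7n+4)=N(3,7,7n+4),\\
N(0,7,7n+6)+N(1,7,7n+6)&=N(2,7,7n+6)+N(3,7,7n+6).
\end{aligned}
\end{equation}

The rank does not explain the case $t=11$. A statistic that does was found by Andrews and Garvan \cite{AG}, building on \cite{G88}. If $\lambda$ has $\omega$ parts equal to $1$, put
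\[
\crank(\lambda)=
\begin{cases}
\lambda_1,&\omega=0,\\
\#\{j:\lambda_j>\omega\}-\omega,&\omega>0.
\end{cases}
\]
Define $M(b,t,n)$ like $N(b,t,n)$, with the crank in place of the rank. Their theorem is that, for $t=5,7,11$,
\begin{equation}\label{eq:AG}
M(b,t,n)=\frac{p(n)}t\qquad\text{if }24n\equiv1\pmod t.
\end{equation}

Atkin and Swinnerton-Dyer \cite{ASD} proved \eqref{eq:dyson} and \eqref{eq:list} by elliptic function methods. Later proofs use Appell--Lerch sums \cite{HM}, harmonic Maass forms \cite{G19} or Hecke--Rogers series \cite{G20}. Like the proof of \eqref{eq:AG}, they all work with generating functions.

On the combinatorial side, Dyson \cite{D69,D89} found maps that explain the generating functions of the rank and the crank, but not their dissections. Garvan, Kim and Stanton \cite{GKS} proved \eqref{eq:ram} by means of $t$-cycles acting on $t$-cores. Their cycles go with a new statistic, which is neither the rank nor the crank. Berkovich and Garvan \cite{BG06,BG08} adapted the $5$-cycle so that it preserves
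\[
\text{BG-rank}(\lambda)=\sum_{j:\ \lambda_j\text{ odd}}(-1)^{j+1}.
\]
To our knowledge, no bijective proof of \eqref{eq:dyson}, \eqref{eq:list} or \eqref{eq:AG} has been given. See \cite{Pak} for background.

We give such proofs here. Let $s$ be the rank and $t\in\{5,7\}$, or let $s$ be the crank and $t\in\{5,7,11\}$. For $24n\equiv1\pmod t$ we construct a permutation $\Gamma$ of $\PP(n)$ such that
\begin{equation}\label{eq:main}
\Gamma^t=1,\qquad s(\Gamma\lambda)\equiv s(\lambda)+1\pmod t.
\end{equation}
This is Theorem \ref{thm:main}. Its proof uses no generating functions and does not assume that the classes have equal size.

The new idea is a link between the rank and $t$-cores. A $t$-core is a vector $x$ in a certain lattice. Iterating Dyson's map lowers the size of a partition by $r(3r-1)/2+mr$. We match this with a translation $x\mapsto x-ru$, where $u$ has squared length $t-3$. The quadratic terms $3r^2/2$ and $(t-3)r^2/2$ then add up to $tr^2/2$, which one component of the $t$-quotient can absorb. Such a vector $u$ exists when
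\[
\frac{t^2-1}{12}=t-3,\qquad\text{that is,}\qquad (t-5)(t-7)=0.
\]

Our bijections use the involution principle of Garsia and Milne \cite{GM}. The auxiliary sets are small, however, and so $\Gamma$ takes only $O(\sqrt n\log n)$ moves on average over $\PP(n)$. We do not prove a polynomial bound for the worst case.

The lattice method also answers a question from \cite[Section 7]{BG08}. Let $p_j(n)$ count the partitions of $n$ with BG-rank $j$. The five families of congruences in \cite[(1.4)--(1.8)]{BG08} can be written as
\begin{equation}\label{eq:BG}
p_j(n)\equiv0\pmod5\qquad\text{if }n-2j^2+j\equiv1,3,4\pmod 5.
\end{equation}
Berkovich and Garvan found $5$-cycles for $n\equiv4\pmod5$ and asked for a combinatorial proof of the other four families. We construct $5$-cycles in every case.

The plan is as follows.

Section \ref{sec:bij} collects the known bijections that we need.

Section \ref{sec:sym} introduces the lattice and its symmetries.

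Section \ref{sec:link} connects the rank and the crank with cores and quotients.

Section \ref{sec:main} constructs $\Gamma$, and Section \ref{sec:other} proves \eqref{eq:list}.

Section \ref{sec:BG} treats \eqref{eq:BG}, and Section \ref{sec:out} lists some open questions.

\section{Four bijections}\label{sec:bij}

Nothing in this section is new. A \emph{bead set} is a set $S\subset\Z$ that differs from $\{0,-1,-2,\ldots\}$ in finitely many places. Its \emph{charge} is
\begin{equation}\label{eq:charge}
\#\{k\ge1:k\in S\}-\#\{k\le0:k\notin S\}.
\end{equation}
Put $B(\lambda)=\{\lambda_j-j+1:j\ge1\}$. This is the negative of Dyson's rank-set \cite{D89}. Every bead set of charge $c$ equals $B(\lambda)+c$ for a unique partition $\lambda$, and
\begin{equation}\label{eq:conj}
k\in B(\lambda')\iff 1-k\notin B(\lambda).
\end{equation}

The first bijection is Littlewood's decomposition into core and quotient, in the form given in \cite{GKS} and \cite[Section 2]{BG08}. For $1\le a\le t$, define a partition $\pi_a$ and an integer $n_a$ by
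\begin{equation}\label{eq:runner}
\{k:a+t(k-1)\in B(\lambda)\}=B(\pi_a)+n_a.
\end{equation}
Then $\lambda$ corresponds bijectively to an arbitrary $t$-tuple of partitions $\vec\pi=(\pi_1,\ldots,\pi_t)$ together with an arbitrary integer vector $(n_1,\ldots,n_t)$ of sum zero. These encode the $t$-quotient and the $t$-core. With $|\vec\pi|=\sum_a|\pi_a|$, one has
\[
|\lambda|=\frac t2\sum_an_a^2+\sum_a an_a+t|\vec\pi|.
\]

From now on $t\in\{5,7,11\}$, and congruences are modulo $t$. Put
\[
\delta=\frac{t^2-1}{24},\qquad a^*=a-\frac{t+1}2\quad(1\le a\le t).
\]
Let $V$ be the space of real vectors $x=(x_0,\ldots,x_{t-1})$ of sum zero, with indices read in $\F_t$, and let
\[
\langle x,y\rangle=\frac1t\sum_ix_iy_i,\qquad Q(x)=\frac12\langle x,x\rangle.
\]
We replace $(n_a)$ by the vector $x$ with $x_{a^*}=a^*+tn_a$. This vector ranges over
\[
X=\{x\in V\cap\Z^t:\ x_i\equiv i\text{ for all }i\}.
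\]
We write $\lambda=[x;\vec\pi]$. Since $\sum_a(a^*)^2=2t\delta$, the size formula becomes
\begin{equation}\label{eq:size}
\big|[x;\vec\pi]\big|=Q(x)-\delta+t|\vec\pi|.
\end{equation}

The second bijection removes a bead; compare \cite{D89} and \cite[Section 3]{BG02}. For any $h\in\Z$, the rule $B(E_h\lambda)=(B(\lambda)\setminus\{h\})+1$ defines a bijection
\begin{equation}\label{eq:E}
E_h:\{\lambda:h\in B(\lambda)\}\to\{\mu:h+1\notin B(\mu)\},\qquad |E_h\lambda|=|\lambda|-h.
\end{equation}
To check the size, let $h=\lambda_j-j+1$. Then $E_h$ deletes $\lambda_j$ and adds $1$ to each of $\lambda_1,\ldots,\lambda_{j-1}$. Some of these entries may be zero.

The third bijection is Dyson's adjoint \cite{D69}, up to conjugation. For $k\ge1$ it is a map
\begin{equation}\label{eq:D}
D_k:\{\lambda:\rank\lambda\ge k\}\to\{\mu:\rank\mu<k+3\},\qquad|D_k\lambda|=|\lambda|-k-1.
\end{equation}
It deletes the first row of $\lambda$ and then attaches a first column of height $\lambda_1-k-1$. This is possible because $\lambda_1-k-1\ge\ell(\lambda)-1$. The result has $\lambda_1-k-1$ parts, each at most $\lambda_1+1$, so its rank is at most $k+2$. The inverse deletes the first column of $\mu$ and then attaches a first row of length $\ell(\mu)+k+1\ge\mu_1-1$. The empty partition has rank $0$ and needs no special treatment.

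The fourth bijection is due to Dyson \cite{D89} and was simplified in \cite{BG02}. For $m\ge1$ it is a size-preserving map
\begin{equation}\label{eq:F}
F_m:\{\lambda:m\in B(\lambda)\}\to\{\mu:\crank\mu\le-m\}.
\end{equation}
If $\lambda_j=j+m-1=:d$, then $\mu=F_m\lambda$ is obtained by breaking this part into $d$ ones.

To see that $F_m$ is a bijection, put $\phi(i)=i-\#\{l:\mu_l>i\}$ for $i\ge0$. This function is strictly increasing and $\phi(0)\le0$. If $\mu$ has $\omega$ ones, then $\crank\mu\le-m$ if and only if $\phi(\omega)\ge m$. For $\mu=F_m\lambda$ we have
\[
\phi(d-1)<m\le\phi(d),\qquad 1\le d\le\omega,
\]
so $\crank\mu\le-m$. Conversely, if $\crank\mu\le-m$, these inequalities hold for exactly one $d$. Merging $d$ ones of $\mu$ then gives a partition with at most $d-m$ parts greater than $d$ and at least $d-m+1$ parts greater than or equal to $d$. Its part in position $d-m+1$ is therefore $d$, as required.

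We also need a size-preserving involution $\lambda\mapsto\lambda^\dagger$ that changes the sign of our statistic. For the rank, $\lambda^\dagger=\lambda'$. For the crank we quote \cite[Appendix A]{BG02}: for $n>1$, an explicit map called pseudo-conjugation is a bijection from the partitions of $n$ with crank $k$ to those with crank $-k$. We use this map for $k>0$, its inverse for $k<0$ and the identity for $k=0$. \emph{Whenever the crank is discussed, we assume that the size $n$ is not $1$.}

Finally we state the involution principle \cite{GM}. Let $Z$ be a finite set whose elements carry signs. A \emph{matching} on $Z$ is a set of disjoint pairs, each made of a positive and a negative element. For a matching $I$, let $U_I^+$ and $U_I^-$ be the sets of unmatched positive and negative elements.

\begin{lemma}\label{lem:paths}
If $I$ and $J$ are matchings on $Z$, then following their pairs alternately gives a bijection
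\[
U_I^+\cup U_J^-\to U_J^+\cup U_I^-.
\]
Different starting points have disjoint paths.
\end{lemma}

Indeed, direct the pairs of $J$ from $+$ to $-$, and those of $I$ from $-$ to $+$. Each element then has at most one incoming and at most one outgoing arrow, so $Z$ splits into directed cycles and paths. The two sets in the lemma are the initial and the terminal points of the paths.

\section{Symmetries of $t$-cores}\label{sec:sym}

In this section we embed $X$ in a lattice and construct some of its isometries. Let
\[
L=\{x\in V\cap\Z^t:\ \text{there are }\alpha,\beta\in\F_t\text{ with }x_i\equiv\alpha i+\beta\text{ for all }i\}.
\]
Up to scale this is one of Craig's lattices \cite[Chapter 8]{CS}, which are known to have extra automorphisms for these three primes. We derive what we need directly.

Let $\rho\in X$ be the vector with $|\rho_i|<t/2$ for all $i$. Let $e_j\in L$ have entry $t-1$ in position $j$ and $-1$ elsewhere. The $e_j$ span $V$, and
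\[
Q(\rho)=\delta,\qquad\langle x,e_j\rangle=x_j\quad(x\in V).
\]
After lifting $\alpha$ and $\beta$ to integers, we can write any $x\in L$ as $\alpha\rho-\beta e_0+tz$ with $z\in V\cap\Z^t$. Put
\[
\gamma=\langle x,\rho\rangle-\delta\alpha=\delta\alpha+\sum_i\rho_iz_i .
\]
We call $\bar x=(\alpha,\beta,\gamma)\in\F_t^3$ the \emph{type} of $x$. It does not depend on the lifts. Expanding the inner product of two such expressions shows that it is an integer, and that
\begin{equation}\label{eq:form}
\langle x,y\rangle\equiv\alpha\gamma'+\alpha'\gamma-\beta\beta'
\qquad\text{if }\bar x=(\alpha,\beta,\gamma),\ \bar y=(\alpha',\beta',\gamma').
\end{equation}
Since $\sum x_i^2$ is even, $Q(x)$ is an integer too, and $Q(x)\equiv\bar Q(\bar x):=\alpha\gamma-\beta^2/2$.

The map $x\mapsto\bar x$ is additive. It is onto, because $\bar\rho=(1,0,\delta)$ and $\bar e_j=(0,-1,j)$. The form in \eqref{eq:form} is nondegenerate, so the kernel is $\{x\in L:\langle x,L\rangle\subset t\Z\}$. Hence every isometry of $L$ induces a linear bijection on types that preserves $\bar Q$.

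The set $X$ consists of the vectors with $\alpha=1$ and $\beta=0$. By \eqref{eq:size},
\begin{equation}\label{eq:xi}
\big|[x;\vec\pi]\big|\equiv n\iff\bar x=\xi_n:=(1,0,n+\delta).
\end{equation}
Note also that
\begin{equation}\label{eq:24}
1-24n\equiv-24(n+\delta).
\end{equation}
So Ramanujan's progression corresponds to the type $(1,0,0)$.

The obvious isometries of $L$ are $-1$ and the coordinate permutations
\[
(P_{\alpha,\beta}x)_{\alpha i+\beta}=x_i\qquad(\alpha\ne0).
\]
The shift $\sigma=P_{1,1}$ sends $e_j$ to $e_{j+1}$. Hence it acts on types with $\alpha=0$ by
\begin{equation}\label{eq:shift}
\sigma(0,\beta,\gamma)=(0,\beta,\gamma-\beta).
\end{equation}

We need one more isometry. Let $w\in X$ be
\[
(0,1,-3,3,-1),\qquad(0,1,2,-4,4,-2,-1),\qquad\rho
\]
for $t=5,7,11$ respectively. In each case $\langle w,w\rangle=t-1$ and $w_1=1$. Define vectors $v_j\in L$ and a linear map $W$ by
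\[
v_0=-e_0,\qquad(v_j)_i=w_{ij+1}\quad(j\neq0),\qquad(Wx)_j=\langle x,v_j\rangle.
\]

\begin{lemma}\label{lem:W}
The map $W$ is an isometry of $L$ with $W^2=1$. It acts on types by $(\alpha,\beta,\gamma)\mapsto(\gamma,-\beta,\alpha)$.
\end{lemma}

To prove this, note that $\langle v_j,v_j\rangle=t-1$ for all $j$. For $j\ne0$ the type of $v_j$ is $(j,1,\gamma)$, where $2j\gamma-1\equiv t-1$ by \eqref{eq:form}. So $\bar v_j=(j,1,0)$, and this also holds for $j=0$. Now let $j\neq k$. Then $\langle v_j,v_k\rangle\equiv-1$ by \eqref{eq:form}. Since $v_j\ne v_k$, the Cauchy--Schwarz inequality gives $1-t\le\langle v_j,v_k\rangle<t-1$. Therefore $\langle v_j,v_k\rangle=-1$, and the $v_j$ have the same Gram matrix as the $e_j$.

Because $w_1=1$, we have $(v_j)_i=(v_i)_j$ for all $i$ and $j$. This says that $We_i=v_i$, so $W$ is an isometry of $V$. The Gram matrix gives $Wv_i=e_i$, so $W^2=1$. If $x\in L$ has type $(\alpha,\beta,\gamma)$, then $(Wx)_j$ is an integer congruent to $\gamma j-\beta$. Thus $Wx\in L$, and its type begins with $\gamma,-\beta$. Applying this to $Wx$ shows that the last entry is $\alpha$. This proves Lemma \ref{lem:W}.

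We draw two consequences. First, for a type $\xi=(\alpha,\beta,\gamma)\ne0$ put
\[
g_\xi=
\begin{cases}
P_{\alpha,\beta},&\alpha\ne0,\\
P_{\gamma,-\beta}W,&\alpha=0,\ \gamma\ne0,\\
P_{-\beta,-\beta}W\sigma,&\alpha=\gamma=0.
\end{cases}
\]
In each case $g_\xi$ takes vectors of type $\xi$ into $X$. As it preserves $\bar Q$,
\begin{equation}\label{eq:g}
g_\xi\ \text{ maps }\ \{x:\bar x=\xi\}\ \text{ bijectively onto }\ \{x:\bar x=(1,0,\bar Q(\xi))\}.
\end{equation}
So every nonzero type provides a copy of the $t$-cores whose sizes lie in one residue class.

Second, let $C=W\sigma W$. By Lemma \ref{lem:W} and \eqref{eq:shift}, it fixes the type $(1,0,0)$. Since it is conjugate to $\sigma$, we have
\begin{equation}\label{eq:C}
C^t=1,\qquad 1+C+\cdots+C^{t-1}=0\quad\text{on }V.
\end{equation}
In particular $C$ fixes no nonzero vector. If $24n\equiv1$, the map $[x;\vec\pi]\mapsto[Cx;\vec\pi]$ therefore splits $\PP(n)$ into orbits of length $t$. For $t=5$ and $n=4$ there is one orbit:
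\[
(4)\to(2,2)\to(1,1,1,1)\to(2,1,1)\to(3,1)\to(4).
\]
This is a uniform version of the proof of \eqref{eq:ram} in \cite{GKS}. What matters for us is that the vectors $x$ in each orbit add up to zero.

\section{The Littlewood decomposition and Dyson's rank}\label{sec:link}

In Sections \ref{sec:link}--\ref{sec:other}, either $s=\rank$ and $t\in\{5,7\}$, or $s=\crank$ and $t\in\{5,7,11\}$. Fix $n\ge0$. Our aim here is to convert the inequality $s(\lambda)\ge m$ into a condition on the core and one component of the quotient.

For the rank, call an index $a\in\{1,\ldots,t\}$ \emph{regular} if
\[
(2a-1)^2\not\equiv1-24n .
\]
For the crank, call every index regular. To each regular $a$ we attach a vector $u_a\in L$, depending on $n$ only modulo $t$, such that
\begin{equation}\label{eq:ua}
\langle x,u_a\rangle\equiv a^*\qquad\text{whenever }\bar x=\xi_n.
\end{equation}
For the crank we take $u_a=e_{a^*}$. For the rank we use the following lemma.

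\begin{lemma}\label{lem:u}
Let $t\in\{5,7\}$, and let $a$ be regular for the rank. There is a vector $u_a\in L$ that satisfies \eqref{eq:ua} and
\[
\langle u_a,u_a\rangle=t-3,\qquad \xi_n-r\bar u_a\ne0\quad\text{for all }r\in\Z.
\]
\end{lemma}

We look for $u_a$ among the vectors $u$ with entries $\rho_{\alpha i+\beta}$, where $\alpha\neq0$. They satisfy $\langle u,u\rangle=2\delta=t-3$. The type of $u$ is $(\alpha,\beta,\gamma)$ with $2\alpha\gamma-\beta^2\equiv-3$. Condition \eqref{eq:ua} reads $\gamma+(n+\delta)\alpha\equiv a^*$, or equivalently
\begin{equation}\label{eq:conic}
\beta^2\equiv3+2a^*\alpha-2(n+\delta)\alpha^2 .
\end{equation}
Every solution of \eqref{eq:conic} has $\alpha\ne0$, since $3$ is not a square modulo $5$ or $7$. If $n+\delta\not\equiv0$, each side takes $(t+1)/2$ values, so a solution exists. If $n+\delta\equiv0$, regularity means $a^*\ne0$, and $\beta=0$, $\alpha=\delta/a^*$ is a solution. To be definite, we take the solution with $(\beta,\alpha)\in\{0,\ldots,t-1\}^2$ lexicographically least.

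Suppose that $\xi_n=r\bar u$. Then $a^*\equiv-3r$ and $2(n+\delta)\equiv-3r^2$. Since $2a-1\equiv2a^*$, formula \eqref{eq:24} gives $(2a-1)^2\equiv36r^2\equiv1-24n$. This contradicts regularity and proves Lemma \ref{lem:u}.

For a regular index $a$, a vector $x$ of type $\xi_n$ and a partition $\mu=[x;\vec\pi]$, define
\begin{equation}\label{eq:S}
c_a(x)=\frac{\langle x,u_a\rangle-a^*}t\in\Z,\qquad S_a(\mu)=B(\pi_a)+c_a(x).
\end{equation}
Thus $S_a(\mu)$ is a bead set of charge $c_a(x)$.

\begin{theorem}\label{thm:link}
Let $a$ be regular, let $k\in\Z$, and put $m=a+t(k-1)$. The map $\Psi_m$ constructed below is a bijection
\begin{align*}
\{\lambda\in\PP(n):s(\lambda)\ge m\}&\to\{\mu\in\PP(n):k\in S_a(\mu)\}&&\text{if }m\ge1,\\
\{\lambda\in\PP(n):s(\lambda)<m\}&\to\{\mu\in\PP(n):k\notin S_a(\mu)\}&&\text{if }m\le0.
\end{align*}
\end{theorem}

Observe that $m\ge1$ if and only if $k\ge1$.

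For the crank, the theorem is a restatement of \eqref{eq:F}. In this case $c_a(x)=n_a$, so by \eqref{eq:runner} the condition $k\in S_a(\mu)$ means $m\in B(\mu)$. In view of \eqref{eq:conj}, we may take
\[
\Psi_m(\lambda)=F_m^{-1}(\lambda^\dagger)\quad(m\ge1),\qquad
\Psi_m(\lambda)=\big(F_{1-m}^{-1}(\lambda)\big)'\quad(m\le0).
\]

Now let $s=\rank$, and write $u=u_a$. For $r\in\Z$ put
\[
\nu_r=n-\frac{r(3r-1)}2-mr,\qquad\text{so that}\qquad\nu_r-\nu_{r+1}=m+3r+1.
\]
We build a graph whose vertices on \emph{level} $r$ are the partitions of $\nu_r$. We use the levels $r\ge0$ if $m\ge1$, and the levels $r\le0$ if $m\le0$. The graph is finite, and it has edges of two kinds.

\emph{Dyson edges.} Let $m\ge1$. Join each $\lambda$ on level $r\ge0$ with $\rank\lambda\ge m+3r$ to $D_{m+3r}\lambda$. By \eqref{eq:D}, the vertices so reached are exactly those on level $r+1$ with rank less than $m+3(r+1)$.

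If $m\le0$, join each $\lambda$ on level $r\le0$ with $\rank\lambda<m+3r$ to $(D_{1-m-3r}\lambda')'$. The vertices so reached are exactly those on level $r-1$ with rank at least $m+3(r-1)$.

In both cases every vertex off level $0$ lies on exactly one Dyson edge. A vertex on level $0$ lies on one precisely when it belongs to the domain stated in the theorem.

\emph{Bead edges.} Let $x$ have type $\xi_n$. Then
\[
Q(x-ru)=Q(x)-r\big(tc_a(x)+a^*\big)+\frac{(t-3)r^2}2 .
\]
Since $m-a^*-\frac12=t(k-\frac12)$, this gives the key identity
\begin{equation}\label{eq:key}
Q(x-ru)+\frac{r(3r-1)}2+mr=Q(x)+t\left(\frac{r(r-1)}2+r\big(k-c_a(x)\big)\right).
\end{equation}
Put $\eta_r=\xi_n-r\bar u$. This type is nonzero by Lemma \ref{lem:u}. Reducing \eqref{eq:key} modulo $t$ gives $\bar Q(\eta_r)\equiv\nu_r+\delta$. By \eqref{eq:g}, the map $x\mapsto g_{\eta_r}(x-ru)$ is therefore a bijection from the vectors of type $\xi_n$ to those of type $\xi_{\nu_r}$. Now define
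\[
\theta_r(x,\vec\pi)=[\,g_{\eta_r}(x-ru);\vec\pi\,].
\]
By \eqref{eq:size}, \eqref{eq:xi} and \eqref{eq:key}, $\theta_r$ is a bijection onto $\PP(\nu_r)$ from the set of pairs $(x,\vec\pi)$ that satisfy
\begin{equation}\label{eq:level}
\bar x=\xi_n,\qquad Q(x)-\delta+t\left(|\vec\pi|+\frac{r(r-1)}2+r\big(k-c_a(x)\big)\right)=n.
\end{equation}
Note that $\theta_0(x,\vec\pi)=[x;\vec\pi]$.

Given a vertex $\theta_r(x,\vec\pi)$, put
\[
h=k+r-c_a(x).
\]
Replacing $r$ by $r+1$ increases the bracket in \eqref{eq:level} by $h$. If $h\in B(\pi_a)$, we compensate by replacing $\pi_a$ with $E_h\pi_a$, keeping $x$ and the other components. Applying $\theta_{r+1}$ gives a vertex on level $r+1$. We join the two vertices by a bead edge, provided that both levels are in use. By \eqref{eq:E}, a vertex on level $r$ is reached in this way from level $r-1$ exactly when its own value of $h$ is not in $B(\pi_a)$.

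So every vertex off level $0$ lies on exactly one bead edge. On level $0$, the condition $h\in B(\pi_a)$ says that $k\in S_a(\mu)$. Hence a vertex on level $0$ lies on a bead edge precisely when it belongs to the codomain stated in the theorem.

\emph{The map $\Psi_m$.} Start at $\lambda$ on level $0$ and follow its Dyson edge. Continue along bead edges and Dyson edges alternately until level $0$ is reached again. The endpoint is $\Psi_m(\lambda)$.

To justify this, let $Z$ be the set of vertices off level $0$, and give level $r$ the sign $(-1)^{r-1}$. The Dyson edges and the bead edges inside $Z$ form two matchings $I$ and $J$. A vertex is unmatched exactly when the corresponding edge leads to level $0$. Such vertices lie on level $\pm1$ and are positive. Lemma \ref{lem:paths} gives a bijection $U_I^+\to U_J^+$. The edges to level $0$ identify these two sets with the domain and the codomain of $\Psi_m$. This completes the proof of Theorem \ref{thm:link}.

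For example, let $t=5$, $n=9$ and $m=1$. Then $a=k=1$, $u=(0,2,-1,1,-2)$, $\nu_1=7$ and $\nu_2=2$. The path from $(7,1,1)$ visits the levels $0,1,2,1,0$:
\[
(7,1,1)\xrightarrow{\text{Dyson}}(2,2,1,1,1)\xrightarrow{\text{bead}}(1,1)
\xrightarrow{\text{Dyson}}(7)\xrightarrow{\text{bead}}(4,3,1,1).
\]
The last four vertices all have $x=(0,6,-3,-2,-1)$ and $c_1(x)=1$. The quotient of $(1,1)$ is empty. The only nonempty component is $\pi_1=(1)$ for $(2,2,1,1,1)$, and $\pi_2=(1)$ for the last two vertices.

\section{Combinatorial proof of \eqref{eq:dyson} and \eqref{eq:AG}}\label{sec:main}

We now pass from inequalities to residue classes. The construction is set up in enough generality to serve in Section \ref{sec:other} as well.

Let $f:\Z\to\Z$ have period $t$, and put
\[
\Delta f(m)=f(m)-f(m-1),\qquad\av(f)=\frac1t\sum_{a=1}^tf(a),\qquad a_0=\frac{t+1}2 .
\]
Call $f$ \emph{admissible} for $n$ if $\Delta f(a)=0$ for every irregular index $a\ne a_0$. This depends only on $n$ modulo $t$. Fix an admissible $f$, and a group $H$ of isometries of $L$ that fix the type $\xi_n$. The group acts on $\PP(n)$ by $g[x;\vec\pi]=[gx;\vec\pi]$.

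We form a signed set of \emph{tokens}. Each $\lambda\in\PP(n)$ owns
\begin{itemize}
\item $|f(0)|$ base tokens, with the sign of $f(0)$;
\item for each $m$ with $1\le m\le s(\lambda)$, $|\Delta f(m)|$ copies of $(\lambda,m)$, with the sign of $\Delta f(m)$;
\item for each $m$ with $s(\lambda)<m\le0$, $|\Delta f(m)|$ copies of $(\lambda,m)$, with the sign of $-\Delta f(m)$.
\end{itemize}
Copies are numbered. The \emph{weight} of a set of tokens is the sum of their signs. By telescoping,
\begin{equation}\label{eq:owner}
\text{the tokens owned by $\lambda$ have weight }f(s(\lambda)).
\end{equation}

Call $(\lambda,m)$ \emph{central} if $m\equiv a_0$. Since $1-a_0\equiv a_0$, the rule
\begin{equation}\label{eq:central}
(\lambda,m)\longleftrightarrow(\lambda^\dagger,1-m),
\end{equation}
with copy numbers preserved, pairs each central token with a central token of opposite sign.

Every other token is given a \emph{destination} in $\PP(n)$. The destination of a base token is its owner. The destination of $(\lambda,m)$ is $\Psi_m(\lambda)$, which is defined because $f$ is admissible. By Theorem \ref{thm:link} and \eqref{eq:charge}, the tokens with destination $\mu=[x;\vec\pi]$ and $m\equiv a$ have weight $\Delta f(a)$ times the charge of $S_a(\mu)$. So all the tokens with destination $\mu$ together have weight
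\[
f(0)+\sum_{a\ne a_0}\Delta f(a)c_a(x)=\av(f)+\frac{\langle x,u_f\rangle}t,
\qquad u_f:=\sum_{a\ne a_0}\Delta f(a)u_a .
\]
Terms with $\Delta f(a)=0$ are omitted from both sums. The equality follows from \eqref{eq:S}, because $a_0^*=0$ and
\[
\sum_{a=1}^ta^*\Delta f(a)=\sum_{a=1}^ta\,\Delta f(a)=tf(0)-t\av(f).
\]
Hence the tokens whose destination lies in a given $H$-orbit $O$ have weight
\begin{equation}\label{eq:orbit}
|O|\av(f)+\frac1t\Big\langle\sum_{[x;\vec\pi]\in O}x,\ u_f\Big\rangle .
\end{equation}

To \emph{cancel} a set of tokens, list its positive and its negative members separately, and pair the $i$-th entries of the two lists for as long as both last. In each list the base tokens come first, followed by the others in increasing order of $m$. Ties are broken by the lexicographic order of the destinations, and then by copy number. We define two matchings on the set of all tokens:
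\begin{itemize}
\item[$I$:] for each $\lambda$, cancel the tokens owned by $\lambda$;
\item[$J$:] pair the central tokens by \eqref{eq:central}, and for each orbit $O$ cancel the tokens with destination in $O$.
\end{itemize}

Now suppose that $24n\equiv1$. Every index other than $a_0$ is then regular, so every $f$ is admissible. Let $f$ be the indicator function of the class $b$ modulo $t$. Let $H$ be generated by $C$, and let $\Omega$ be the set of its orbits on $\PP(n)$.

By \eqref{eq:owner}, the matching $I$ leaves one positive token unmatched for each $\lambda$ with $s(\lambda)\equiv b$, and nothing else. By \eqref{eq:C}, the weight \eqref{eq:orbit} is $t\cdot\frac1t+0=1$. So $J$ leaves one positive token unmatched for each orbit, and nothing else. Lemma \ref{lem:paths} now gives a bijection
\[
\Phi_b:\{\lambda\in\PP(n):s(\lambda)\equiv b\}\to\Omega .
\]
The set $\Omega$ does not depend on $b$. Reading $b$ modulo $t$, we put
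\[
\Gamma\lambda=\Phi_{b+1}^{-1}\Phi_b(\lambda)\qquad\text{if }s(\lambda)\equiv b.
\]
This permutation satisfies \eqref{eq:main}.

It remains to see what it costs to compute $\Gamma$. No list of partitions is needed. The $I$-partner of a token is determined by the tokens of its owner. To find the $J$-partner of a noncentral token, we compute its destination and the $t$ members $\mu$ of that orbit. The tokens sent to this orbit are read off from the sets $S_a(\mu)$, each being described by its destination and its value of $m$. We pick the partner and, unless it is a base token, recover its owner with the relevant $\Psi_m^{-1}$.

By a \emph{move} we mean one step along $I$, $J$, a Dyson edge or a bead edge. For the crank, one use of $\Psi_m^{\pm1}$ also counts as a move. A move consists of a bounded number of the elementary maps of Sections \ref{sec:bij} and \ref{sec:sym}, and the inspection of $O(n)$ tokens. Let
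\[
\Lambda(n)=\sum_{\lambda\in\PP(n)}\ell(\lambda)=\sum_{m,r\ge1}p(n-mr).
\]
The second equality holds because $p(n-mr)$ counts the partitions of $n$ in which $m$ occurs at least $r$ times.

Evaluate $\Phi_b$ on its whole domain. Here $|\Delta f|\le1$, so each pair $(\lambda,m)$ carries at most one token. The paths in Lemma \ref{lem:paths} are disjoint. Thus each token is visited at most once, and each edge of each graph in Section \ref{sec:link} is used at most once. Since $|s(\lambda)|\le\ell(\lambda)+\ell(\lambda')$, there are at most $3\Lambda(n)$ tokens, and at most $2\Lambda(n)$ of them are not base tokens. The graphs for all $m\in\Z$ together have
\[
2\sum_{m,r\ge1}p\Big(n-\frac{r(3r-1)}2-mr\Big)\le2\Lambda(n)
\]
vertices off level $0$, and hence at most $4\Lambda(n)$ edges. So at most $7\Lambda(n)$ moves are made in all. The same holds for $\Phi_b^{-1}$, which runs along the same paths backwards.

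The mean number of parts $\Lambda(n)/p(n)$ is trivially at most $n$, and it is $O(\sqrt n\log n)$ by \cite{KL}. We have proved the following.

\begin{theorem}\label{thm:main}
Let $s$ be Dyson's rank and $t\in\{5,7\}$, or let $s$ be the Andrews--Garvan crank and $t\in\{5,7,11\}$. Suppose that $24n\equiv1\pmod t$. Then $\Gamma$ is a permutation of $\PP(n)$ of order $t$ that increases $s$ by $1$ modulo $t$. In particular, \eqref{eq:dyson} and \eqref{eq:AG} hold. The number of moves needed to compute $\Gamma\lambda$, averaged over $\lambda\in\PP(n)$, is at most
\[
\frac{14t\,\Lambda(n)}{p(n)}=O(\sqrt n\log n).
\]
\end{theorem}

\section{Identities in the other residue classes}\label{sec:other}

We turn to \eqref{eq:list}. Let $G$ be the group generated by $-1$, $W$ and the $P_{\alpha,\beta}$. It is finite, because it consists of isometries of a positive definite lattice. In this section $H$ is the stabilizer of $\xi_n$ in $G$. The sum of the vectors in an $H$-orbit need not vanish, but it lies in the space $V^H$ of fixed vectors. This space is small.

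\begin{lemma}\label{lem:fixed}
If $n+\delta\not\equiv0$, then $\dim V^H\le1$.
\end{lemma}

We first show that $G$ induces the whole orthogonal group of $\bar Q$, which has order $2t(t^2-1)$. By \eqref{eq:g}, $G$ is transitive on the $t^2-1$ nonzero types with $\bar Q=0$. The stabilizer of $(0,0,1)$ contains $\sigma$ and $-P_{-1,0}$. These send $(0,\beta,\gamma)$ to $(0,\beta,\gamma-\beta)$ and to $(0,-\beta,\gamma)$, so they induce a group of order at least $2t$. The claim follows.

Let $T$ be the set of types with $\bar Q\equiv n+\delta$. By \eqref{eq:g} it is a single $G$-orbit, so $T\cong G/H$. Any two types $\xi,\eta\in T$ are interchanged by an element of $G$. Indeed,
\[
\bar Q(\xi-\eta)+\bar Q(\xi+\eta)\equiv4(n+\delta)\not\equiv0,
\]
so we may use either the reflection along $\xi-\eta$ or the negative of the reflection along $\xi+\eta$.

We finish with Gelfand's classical argument. Every $G$-invariant matrix indexed by $T\times T$ is symmetric, so these matrices form a commutative algebra. Hence each irreducible representation of $G$ occurs at most once in $\mathbb C[G/H]$. The representation $V\otimes\mathbb C$ is irreducible, because the $P_{\alpha,\beta}$ permute the coordinates doubly transitively. By Frobenius reciprocity its multiplicity is $\dim V^H$. This proves Lemma \ref{lem:fixed}.

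As a result, an identity needs to be checked for only one value of $n$.

\begin{theorem}\label{thm:test}
Let $n_0\ge0$ satisfy $t\nmid p(n_0)$. Let $f$ be admissible for $n_0$, with $\av(f)=0$. If
\begin{equation}\label{eq:rel}
\sum_{\lambda\in\PP(n)}f(s(\lambda))=0
\end{equation}
holds for $n=n_0$, then it holds for all $n\equiv n_0\pmod t$. Moreover, the matchings $I$ and $J$ give a bijection between the partitions of $n$ with $f(s(\lambda))>0$ and those with $f(s(\lambda))<0$, each taken with multiplicity $|f(s(\lambda))|$.
\end{theorem}

For the proof, note that $n_0+\delta\not\equiv0$ by \eqref{eq:ram}. The group $H$ and the vector $u_f$ are the same for all $n\equiv n_0$. Put
\[
z=\sum_{[x;\vec\pi]\in\PP(n_0)}x\in V^H.
\]
Then $z_1\equiv p(n_0)\not\equiv0$, so $z$ spans $V^H$ by Lemma \ref{lem:fixed}. We compute the weight of all tokens for $n_0$ in two ways. It is $0$ by \eqref{eq:owner} and the hypothesis. It is $\langle z,u_f\rangle/t$ by \eqref{eq:central} and \eqref{eq:orbit}. Hence $u_f$ is orthogonal to $V^H$.

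It follows that the weight \eqref{eq:orbit} vanishes for every orbit and every $n\equiv n_0$. So $J$ leaves no token unmatched, and Lemma \ref{lem:paths} gives a bijection $U_I^+\to U_I^-$. By \eqref{eq:owner}, this is the bijection asserted in Theorem \ref{thm:test}.

We apply the theorem to the rank. The data are as follows.
\[
\begin{array}{c|c|c|l|c}
t&n_0&p(n_0)&\text{ranks of the partitions of }n_0&\text{irregular indices}\\ \hline
5&1&1&0&\text{none}\\
5&2&2&\pm1&\text{none}\\
7&0&1&0&1,\ 7\\
7&1&1&0&\text{none}\\
7&2&2&\pm1&2,\ 6\\
7&3&3&0,\pm2&\text{none}\\
7&4&5&0,\pm1,\pm3&\text{none}\\
7&6&11&0,\pm1,\pm1,\pm2,\pm3,\pm5&3,\ 5
\end{array}
\]
Each equality in \eqref{eq:list} has the form \eqref{eq:rel}, where $f$ takes the values $0,\pm1$ and $\av(f)=0$. The fourth column shows that it holds at $n_0$. Admissibility needs checking only for $t=7$ and $n_0=0,2,6$. Writing $\mathbf 1_b$ for the indicator function of the class $b$, the three functions are
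\[
\mathbf 1_2-\mathbf 1_3,\qquad\mathbf 1_0-\mathbf 1_3,\qquad\mathbf 1_0+\mathbf 1_1-\mathbf 1_2-\mathbf 1_3 .
\]
Their differences $\Delta f$ are supported on the indices $\{2,3,4\}$, $\{1,3,4,7\}$ and $\{2,4,7\}$. In each case these avoid the irregular indices. We conclude:

\begin{theorem}\label{thm:list}
For each equality in \eqref{eq:list}, the matchings $I$ and $J$ give a bijection between the sets of partitions counted by its two sides.
\end{theorem}

For the crank every $f$ is admissible. Each residue class with $24n\not\equiv1$ contains some $n_0\ne1$ with $t\nmid p(n_0)$. One can take the least nonnegative member of the class, with four exceptions: $n_0=6,8,23$ serve for the class $1$ modulo $5,7,11$, and $n_0=19$ serves for the class $8$ modulo $11$. Theorems \ref{thm:main} and \ref{thm:test} therefore give a bijective proof of \emph{every} integer linear relation among the $M(b,t,n)$ that has coefficient sum zero and holds on a residue class of $n$ modulo $t$.

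\section{Five-cycles on partitions with prescribed BG-rank}\label{sec:BG}

In this section $t=5$, so $\delta=1$. A partition has BG-rank $j$ exactly when its $2$-core has size $2j^2-j$ \cite{BG06,CJW}. The $2$-quotient therefore identifies the partitions counted by $p_j(n)$ with the ordered pairs of partitions of total size
\[
d=\frac{n-2j^2+j}2 .
\]
We may assume that $d$ is a nonnegative integer. The hypothesis of \eqref{eq:BG} then says that $d\equiv2,3,4$. Statistics that split such pairs into five equal classes were found by Hammond and Lewis \cite{HL} and by Garvan \cite{G09}. We construct a $5$-cycle, by repeating the argument of Lemma \ref{lem:W} in $V\oplus V$.

Let $L_2$ be the lattice of pairs of vectors in $L$ whose types $(\alpha,\beta_1,\gamma_1)$ and $(\alpha,\beta_2,\gamma_2)$ have the same first entry. We say that such a pair has type $(\alpha,\beta_1,\beta_2,\gamma)$, where $\gamma=\gamma_1+\gamma_2$. By \eqref{eq:form}, the inner product on $L_2$ is congruent to
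\[
\alpha\gamma'+\alpha'\gamma-\beta_1\beta_1'-\beta_2\beta_2' .
\]
As in Section \ref{sec:sym}, isometries of $L_2$ act on types. A pair of partitions has total size congruent to $d$ exactly when its two vectors in $X$ form an element of type $(1,0,0,d+2)$.

For $j\ne0$, let $\rho^{j,c}$ be the vector with entries $\rho_{ij+c}$. Put
\[
y_j=(\rho^{j,1},\rho^{j,0}),\qquad z_j=(\rho^{j,0},\rho^{j,1}),\qquad y_0=(-e_0,0),\qquad z_0=(0,-e_0).
\]
These ten vectors have squared length $4$. It follows as before that $y_j$ has type $(j,1,0,0)$ and $z_j$ has type $(j,0,1,0)$, for all $j$. The congruence for inner products and the Cauchy--Schwarz inequality now force
\[
\langle y_j,y_k\rangle=\langle z_j,z_k\rangle=-1\quad(j\ne k),\qquad\langle y_j,z_k\rangle=0\quad(\text{all }j,k).
\]
Define
\[
W_2x=\big((\langle x,y_j\rangle)_j,\ (\langle x,z_j\rangle)_j\big),\qquad x\in V\oplus V.
\]
The entries of our vectors are symmetric in $i$ and $j$, so $W_2(e_i,0)=y_i$ and $W_2(0,e_i)=z_i$. The inner products above show that $W_2$ is an isometry and that $W_2^2=1$. If $x\in L_2$ has type $(\alpha,\beta_1,\beta_2,\gamma)$, the two halves of $W_2x$ have integer entries congruent to $\gamma j-\beta_1$ and $\gamma j-\beta_2$. Hence $W_2$ preserves $L_2$ and acts on types by
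\[
(\alpha,\beta_1,\beta_2,\gamma)\mapsto(\gamma,-\beta_1,-\beta_2,\alpha).
\]

Take $(b_1,b_2)=(1,1)$, $(1,2)$ or $(2,2)$ according as $d\equiv2$, $3$ or $4$. Then $-b_1^2-b_2^2\equiv2(d+2)$. So the isometry $\sigma^{b_1}\oplus\sigma^{b_2}$ sends the type $(1,0,0,d+2)$ to $(1,-b_1,-b_2,0)$, the last entry being forced by the squared length. Consequently
\[
R=W_2(\sigma^{b_1}\oplus\sigma^{b_2})
\]
sends it to $(0,b_1,b_2,1)$. By \eqref{eq:shift}, this last type is fixed by $\sigma^{b_2}\oplus\sigma^{-b_1}$. That map has order $5$ and fixes no nonzero vector, because $b_1b_2\not\equiv0$. Thus
\[
C_2=R^{-1}(\sigma^{b_2}\oplus\sigma^{-b_1})R
\]
is an isometry that permutes the vectors of type $(1,0,0,d+2)$ in cycles of length $5$. We let it act on a pair of partitions through their two $5$-cores, keeping both $5$-quotients. By \eqref{eq:size}, the total size is unchanged. This gives the following.

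\begin{theorem}\label{thm:BG}
If $n-2j^2+j\equiv1,3,4\pmod5$, then $C_2$, acting on the $2$-quotient, splits the partitions of $n$ with BG-rank $j$ into orbits of length $5$.
\end{theorem}

\section{Outlook}\label{sec:out}

The proof shows where the rank parts company with the prime $11$. The lattice $L$ makes sense for every prime $t\ge5$. A vector with $\alpha\ne0$ has entries that are distinct modulo $t$, so its squared length is at least
\[
2\delta=t-3+\frac{(t-5)(t-7)}{12}.
\]
A nonzero vector with $\alpha=0$ has squared length $t^{-2}\sum_{i<j}(x_i-x_j)^2\ge t-1$. So the vector of squared length $t-3$ that is needed in \eqref{eq:key} exists only for $t=5$ and $t=7$.

Irregular indices other than $a_0$ occur for $n\equiv0,3\pmod5$ and for $n\equiv0,2,6\pmod7$. These are the classes in which the dissections of \cite{ASD} contain Lambert series as well as products. It would be interesting to obtain those terms combinatorially from the levels on which $\xi_n-r\bar u$ vanishes.

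Finally, we do not know whether the paths in Sections \ref{sec:link} and \ref{sec:main} always have polynomial length. Nor do we know how to avoid the involution principle. A direct description of $\Psi_m$ for the rank would be a natural first step.

\end{document}
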